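# On the Cauchy problem for $D_t^2-\sum D_i\,a_{ij}(t,x)D_j$: the Gevrey index 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $D_t^2-\sum D_ia_{ij}(t,x)D_j$ in any number of space variables, where $(a_{ij})$ is an arbitrary nonnegative matrix, $C^N$ in $t$ and Gevrey in $x$. We prove that the Cauchy problem is well-posed in the Gevrey class of order $s<\min\{3,1+N/2\}$, and for a short time at the critical order. We also prove that the Cauchy problem for $D_t^2-(D_1+2tx_1D_2)^2$ is not locally solvable for any $s>3$. Thus 3 is the exact Gevrey index of the class of second order hyperbolic operators with zero subprincipal symbol. This answers a question of Nishitani.

## 1. Introduction

This paper deals with the operators
$$P=D_t^2-\sum_{i,j=1}^nD_ia_{ij}(t,x)D_j+\sum_{j=1}^nb_j(t,x)D_j+c(t,x),\qquad D_t=-i\partial_t,\quad D_j=-i\partial_{x_j},\tag{1.1}$$
where $(a_{ij})$ is real symmetric and $a(t,x,\xi)=\sum a_{ij}\xi_i\xi_j\ge0$, and with the Cauchy problem
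$$Pu=0\ \text{ in }[0,T']\times\mathbb R^n,\qquad D_t^ju(0,x)=u_j(x),\quad j=0,1.\tag{1.2}$$
The main case is $b_j=c=0$. For $C^N$ coefficients depending only on $t$, Colombini, Jannelli and Spagnolo [5] proved well-posedness in the Gevrey class of order $s<1+N/2$ and showed that this bound is optimal. With dependence on $x$ the same result holds for $N\le2$ (Nishitani [13], see also [9]), that is, up to the index 2 of Bronshtein's general theorem [4].

Results beyond 2 have required more structure. For $n=1$, Colombini and Nishitani treated sums of powers [6], reached $1+N/2$ for products $b(t)a(x)$ [7], and reached $5/2$ for general $C^3$ coefficients [8]. For $n\ge2$ there are sharp results when the double characteristics form a manifold on which the spectral type of the Hamilton map does not change ([3], [14], [17]). That theory also gives an operator with zero subprincipal symbol which is ill-posed for $s>5$ ([3], [14]). In [16] Nishitani asked whether there is any $\bar s>2$ such that the Weyl quantization of every hyperbolic quadratic form with analytic coefficients is well-posed for $s<\bar s$. He showed there that no such $\bar s$ exists for operators of order at least three.

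We write $f\in\mathcal G^s$ if $|\partial^\alpha f|\le CA^{|\alpha|}|\alpha|!^s$ on $\mathbb R^n$ for some $C,A$, and $\mathcal G_0^s=\mathcal G^s\cap C_0^\infty$. We write $f\in C^N(J;\mathcal G^s)$ if the norms $\|\partial_x^\alpha f(\cdot,x)\|_{C^N(J)}$ satisfy the same bounds. Here $C^N=C^{k,\sigma}$ if $N=k+\sigma$ with $0<\sigma\le1$. Our results are the following.

**Theorem 1.1.** *Let $N>0$ and $1<s\le s^*=\min\{3,1+N/2\}$, and let $J$ be an open interval containing $[0,T]$. Assume $a_{ij}\in C^N(J;\mathcal G^s)$, $b_j,c\in C^0(J;\mathcal G^s)$, and*
$$a(t,x,\xi)\ge0,\qquad |b(t,x)\cdot\xi|^4\le C\,a(t,x,\xi)|\xi|^2\qquad\text{on }J\times\mathbb R^{2n}.\tag{1.3}$$
*Then for any $u_0,u_1\in\mathcal G_0^s$ the problem (1.2) has a unique solution $u\in C^2([0,T'];\mathcal G_0^s)$, and the speed of propagation is finite. Here $T'=T$ if $s<s^*$, while $T'>0$ may depend on the data if $s=s^*$.*

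Proposition 5.1 gives the corresponding estimate.

**Theorem 1.2.** *Let $n\ge2$, $s>3$ and $P_0=D_t^2-(D_1+2tx_1D_2)^2$. There are data in $\mathcal G^s_0$ for which the Cauchy problem for $P_0$ has no $C^2$ solution in $\Omega\cap\{t\ge0\}$, for any neighborhood $\Omega$ of the origin.*

**Corollary 1.1.** *Let $p(t,x,\tau,\xi)$ be a real quadratic form in $(\tau,\xi)$ whose coefficients are Gevrey of order $s$ near the origin. Assume that $p(t,x,1,0)\ne0$ and that the roots in $\tau$ are real. Then the Cauchy problem for the Weyl quantization of $p$ is well-posed in $\mathcal G^s$ near the origin if $1<s<3$, and locally solvable if $s=3$. For $n\ge2$ the number 3 cannot be increased, even for polynomial coefficients.*

So Nishitani's question has a positive answer, and the best value is $\bar s=3$.

**Remark 1.1.** By Theorem 1.2 and the examples of [5], the index $s^*$ is optimal for every $N$ when $n\ge2$. We do not claim that 3 is optimal when $n=1$, where [7] goes beyond it for products. Unlike [7], we assume hyperbolicity on a neighborhood of $[0,T]$. Condition (1.3) is weaker than the usual Levi condition $|b\cdot\xi|^2\le Ca$.

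To see where 3 comes from, take smooth coefficients and frequencies $|\xi|\approx\lambda$. A Gevrey weight supplies a damping of size $\lambda^{1/s}$. By the decomposition of Fefferman and Phong [10], $a=\lambda^2\sum f_j^2$ with $f_j$ of class $C^{1,1}$ in $(t,x,\xi/\lambda)$. Localizing to a cell of size $r$ in these variables costs $1/r$. Replacing $f_j$ by an affine function on the cell costs $\lambda r^2$. The damping pays for both if $r=\lambda^{-1/3}$ and $s\le3$.

We are left with model operators built from affine symbols. These are Klein–Gordon operators in a constant electromagnetic field. Their spectral type may change from cell to cell, so we need one estimate valid for all of them. The usual energy does not provide it: for $D_t^2-\lambda^2t^2$ it grows by a factor $\lambda^{1/6}$ in time $\lambda^{-1/3}$. In this example, however, the energy divided by the frequency stays bounded. We therefore work half a derivative below the energy norm. The central step, Proposition 2.1, shows that in this norm the estimate is uniform over all models.

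## 2. Norms and model operators

Throughout, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$, and $\mathcal S$ is the Schwartz space. "Interpolation" means interpolation between the norms defined by powers of positive self-adjoint operators.

A *family* is a tuple $\Phi=(\Phi_0,\dots,\Phi_k)$ of symmetric operators $\mathcal S(\mathbb R^d)\to\mathcal S(\mathbb R^d)$. Given $\mu>0$, let $W$ be the square root of the Friedrichs extension of $\mu^2+\sum_{j\ge0}\Phi_j^2$, and put
$$\|u\|_\sigma=\|W^\sigma u\|,\qquad Q_\Phi=(\Phi_0-i\mu)^2-\sum_{j\ge1}\Phi_j^2 .$$
The estimate we want is
$$\mu\|u\|_{1/2}\le C\|Q_\Phi u\|_{-1/2},\qquad u\in\mathcal S.\tag{2.1}$$
In this section the constants implicit in $\lesssim$ and $\approx$ depend only on $k$.

**Lemma 2.1.** *Let $\Phi$ and $L$ be families, possibly on different spaces, and assume that $L$ satisfies (2.1). Let $I$ be an isometry of the $L^2$ spaces such that $I$ and $I^*$ preserve $\mathcal S$. Put $B_j=L_jI-I\Phi_j$ and assume*
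$$\|B_j\|\le\varepsilon\mu,\qquad\|L_lB_j-B_j\Phi_l\|\le\varepsilon\mu^2\qquad(0\le j,l\le k).$$
*If $\varepsilon\le\varepsilon(k,C)$, then $\Phi$ satisfies (2.1) with a constant $\lesssim C$.*

*Proof.* We may assume $\varepsilon\le1$. By the hypotheses and their adjoints, $I,I^*$ have norm $\lesssim1$ and $B_j,B_j^*$ have norm $\lesssim\varepsilon\mu$, both for $\|\cdot\|_0$ and for $\|\cdot\|_1$. By interpolation and duality the same holds for $\|\cdot\|_{\pm1/2}$.

Let $\tilde\Phi_0=\Phi_0-i\mu$ and $\tilde\Phi_j=\Phi_j$ for $j\ge1$, and define $\tilde L_j$ likewise. By interpolation these operators have norm $\lesssim1$ from $\|\cdot\|_{1/2}$ to $\|\cdot\|_{-1/2}$. Since $Q_LI-IQ_\Phi=\sum\pm(\tilde L_jB_j+B_j\tilde\Phi_j)$ and $u=I^*Iu$,
$$\mu\|u\|_{1/2}\lesssim\mu\|Iu\|_{1/2}\le C\|Q_LIu\|_{-1/2}\lesssim C\big(\|Q_\Phi u\|_{-1/2}+\varepsilon\mu\|u\|_{1/2}\big).\qquad\square$$

**Proposition 2.1.** *If each $\Phi_j$ is a real affine combination of the operators $x_l$, $D_{x_l}$, then (2.1) holds for all $\mu>0$, with $C$ depending only on $k$.*

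The rest of this section is the proof. We write $Q=Q_\Phi$.

### 2.1. A normal form

We have $[\Phi_j,\Phi_l]=-iF_{jl}$ with $F$ real and skew. Adding zero operators, we may assume $k+1=2q\ge4$.

We may also assume that $F$ is invertible. Indeed, let $Y_0,\dots,Y_k$ be the operators $y_l,D_{y_l}$ in $q$ new variables. The commutator matrix of $L_j=\Phi_j+\varepsilon Y_j$ is invertible for all small $\varepsilon>0$. For small $\varepsilon$, Lemma 2.1 applies with $Iu=u\otimes\chi$, where $\chi\in\mathcal S$ and $\|\chi\|=1$.

Let $G=\operatorname{diag}(1,-1,\dots,-1)$. Since $\det(GF)<0$ and the dimension is even, $GF$ has a positive and a negative eigenvalue. As $GF$ is skew for the Lorentz form $G$, the two eigenvectors are null. They span an invariant plane $\Pi$ of signature $(1,1)$, and $Fx\cdot y=0$ for $x\in\Pi$ and $y$ in its $G$-orthogonal complement. Choose a $G$-orthonormal basis $f_0,\dots,f_k$, with $f_0$ timelike and $f_0,f_1\in\Pi$, such that
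$$e_0=(1,0,\dots,0)=\gamma(f_0+\beta f_2),\qquad0\le\beta<1,\quad\gamma=(1-\beta^2)^{-1/2}.$$
For a vector $f$ put $\Phi(f)=\sum f^j\Phi_j$. Then $\Phi_0^2-\sum_{j\ge1}\Phi_j^2=\Phi(f_0)^2-\sum_{j\ge1}\Phi(f_j)^2$. Moreover $[\Phi(f_0),\Phi(f_1)]\ne0$, and both operators commute with $\pi_j=\Phi(f_j)$ for $j\ge2$.

The estimate (2.1) is unchanged if $\Phi$ and $\mu$ are multiplied by the same positive number. It is also invariant under affine symplectic transformations [11, Theorem 18.5.9]. After a possible change of sign of $f_1$, we may therefore assume
$$\Phi(f_0)=\tau:=D_z,\qquad\Phi(f_1)=z,$$
where $z$ is one of the variables and the $\pi_j$ act in the others. Put
$$p=\tau+\beta\pi_2,\qquad\delta=\gamma\mu,\qquad\partial=\partial_z+\delta,\qquad\tilde\pi=\pi_2+i\beta\delta,\qquad H=\tilde\pi^2+\sum_{j\ge3}\pi_j^2,$$
$$\Psi=(p,\ z,\ \pi_2/\gamma,\ \pi_3,\dots,\pi_k),\qquad\|v\|_\Psi^2=\mu^2\|v\|^2+\sum\|\Psi_jv\|^2 .$$
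Since $\Phi_0=\gamma p$, expanding the squares gives
$$-Q=\partial^2+z^2+H=2i\partial p+\mu^2+\sum\Psi_j^2.\tag{2.2}$$
The vectors $f_1,\gamma(\beta f_0+f_2),f_3,\dots,f_k$ form an orthonormal basis of $e_0^\perp$, and the second corresponds to the operator $\beta\gamma p+\pi_2/\gamma$. Hence
$$\|u\|_1^2\approx\|u\|_\Psi^2+\gamma^2\|pu\|^2.\tag{2.3}$$

We shall use the Fourier multipliers $S=(\partial+1)^{-1}$ and $\omega=|S|^{-1}=(\tau^2+(\delta+1)^2)^{1/2}$. They commute with every $\Psi_j$ except $z$, and
$$S^\sigma zS^{-\sigma}=z-\sigma S,\qquad S^\sigma z^2S^{-\sigma}=z^2-2\sigma zS+\sigma(\sigma+1)S^2.\tag{2.4}$$
From $[p,z]=-i$ and $\tau=p-\beta\pi_2$ we get
$$\|v\|\le\|v\|_\Psi,\qquad\|\omega v\|\lesssim\gamma\|v\|_\Psi,\qquad\|m(\tau)v\|_\Psi\lesssim\|v\|_\Psi\ \text{ if }|m|+|m'|\lesssim1.\tag{2.5}$$
For $u\in\mathcal S$ we set
$$v=S^{1/2}u,\qquad[u]^2=\||p|^{1/2}u\|^2+\|v\|_\Psi^2.$$

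### 2.2. Recovering half a derivative

The next lemma uses the equation to control $|p|^{1/2}u$ by $\|v\|_\Psi$. It is related in spirit to the estimates for forward–backward equations in [1], [2].

**Lemma 2.2.** *We have $\|u\|_{1/2}^2\lesssim\gamma[u]^2$. There is an operator $M_0$ on $\mathcal S$ such that*
$$[M_0u]\lesssim[u],\qquad\delta[u]^2\lesssim\delta\|v\|_\Psi^2+|(Qu,M_0u)|.$$

*Proof.* Let $b=\max_j|[\Psi_j,p]|\ge1$, and define
$$r=(b^2/\omega)^{1/3},\qquad\Lambda=(p^2+r^2)^{1/2},\qquad\Theta=p/\Lambda.$$
These are smooth functions of the commuting operators $\tau,p$, with polynomially bounded derivatives. For any such function $f$ we have $[\Psi_j,f]=[\Psi_j,\tau]f_\tau+[\Psi_j,p]f_p$. Note that $|r_\tau|\le r$, $|\Theta_\tau|\le1$ and $\Theta_p=r^2\Lambda^{-3}\le1/r$. Also $(b/r)^2=\omega r$, so that
$$\|(b/r)v\|=\|r^{1/2}u\|\le\|\Lambda^{1/2}u\|.$$

For an index $j$ realizing the maximum, $[\Psi_j,(b/r)\Theta]=\pm i\omega r^4\Lambda^{-3}+O(b/r)$. Applying this to $v$ and pairing with $v$ gives $\|r^2\Lambda^{-3/2}u\|^2\lesssim\|v\|_\Psi\|\Lambda^{1/2}u\|$. Since $\frac34\Lambda\le p\Theta+r^4\Lambda^{-3}$, it follows that
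$$\|\Lambda^{1/2}u\|^2\lesssim(p\Theta u,u)+\|v\|_\Psi^2\le[u]^2.\tag{2.6}$$
Consequently $\|\Theta v\|_\Psi\lesssim\|v\|_\Psi+\|(b/r)v\|\lesssim[u]$.

Take $M_0=\delta S^*\Theta$. Then $[M_0u]\lesssim[u]$ by (2.5). By (2.2), $Q=-2iS^{-1}p+Q'$ with $Q'=2ip-\mu^2-\sum\Psi_j^2$. Thus
$$(Qu,S^*\Theta u)=-2i(p\Theta u,u)+(S^{1/2}Q'S^{-1/2}v,\ \omega S^*\Theta v).$$
By (2.4) and (2.5) the last term is $O(\|v\|_\Psi[u])$. Since $|p|\le\Lambda$, (2.6) now gives $[u]^2\lesssim|(Qu,S^*\Theta u)|+\|v\|_\Psi[u]$. This proves the assertions on $M_0$.

For the first assertion let $\Lambda_1=\gamma\Lambda+\omega/\gamma$ and $U(\sigma)=e^{-\sigma\Lambda_1}u$. Integrating the derivative of $(WU,U)$ gives
$$\|u\|_{1/2}^2\le\int_0^\infty(\|U'\|^2+\|U\|_1^2)\,d\sigma.$$
We estimate the right side by means of (2.3). First, by (2.5) and (2.6),
$$\int_0^\infty(\|U'\|^2+\gamma^2\|pU\|^2)\,d\sigma\le\|\Lambda_1^{1/2}u\|^2=\gamma\|\Lambda^{1/2}u\|^2+\gamma^{-1}\|\omega v\|^2\lesssim\gamma[u]^2.$$
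Next, $\Psi_jU=e^{-\sigma\Lambda_1}(\Psi_j-\sigma[\Psi_j,\Lambda_1])u$, where $|[\Psi_j,\Lambda_1]|\le(1+b/r)\Lambda_1$. Since $\Lambda_1^{-1}\le\gamma/\omega$,
$$\int_0^\infty\|U\|_\Psi^2\,d\sigma\lesssim\gamma\Big(\mu^2\|v\|^2+\sum\|S^{1/2}\Psi_ju\|^2+\|(1+b/r)v\|^2\Big)\lesssim\gamma[u]^2.\qquad\square$$

### 2.3. A weighted energy

We now treat $z$ as a time variable. For a weight $g(z)$ put
$$M_1=(S^*)^{1/2}g\,\partial S^{1/2},\qquad M_2=(S^*)^{3/2}g\,S^{3/2}.$$

**Lemma 2.3.** *If $\delta\ge8$ and $g=1$, then $\delta\|v\|_\Psi^2\le2|(Qu,M_1u)|$. If $\delta\le8$ and $g=e^{-K\arctan z}$ with a suitable absolute constant $K$, then*
$$\delta(\|v\|_\Psi^2+\|u\|^2)\lesssim|(Qu,M_1u)|+|(Qu,M_2u)|.$$

*Proof.* Let $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ in the variables other than $z$. Integrals are taken in $z$. Define
$$E_0=|\partial v|^2+|\tilde\pi v|^2+\sum_{j\ge3}|\pi_jv|^2+z^2|v|^2,\qquad E_1=E_0+2\beta\operatorname{Re}\langle\tilde\pi v,-i\partial v\rangle.$$
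Completing the square gives
$$E_1=|(p-i\delta\gamma^{-2})v|^2+\gamma^{-2}|\tilde\pi v|^2+\sum_{j\ge3}|\pi_jv|^2+z^2|v|^2\ge0,\qquad\int E_1=\|v\|_\Psi^2.$$
From (2.2) and $\tilde\pi^*=\tilde\pi-2i\beta\delta$ we obtain
$$-2\operatorname{Re}\langle Qv,\partial v\rangle=E_0'+2\delta E_1-2z|v|^2.$$

Let $v_j=S^jv$, so that $\partial v_{j+1}=v_j-v_{j+1}$, and let $w=zv_1-\frac34v_2$. By (2.4), $-Qv=-S^{1/2}Qu+w$. Also $\partial w=zv-w+\frac14v_1$. We multiply the energy identity by $g$, integrate, and move $\partial$ from $v$ to $w$. The terms $z|v|^2$ cancel, and we find
$$\int(-g'E_0+2\delta gE_1)=-2\operatorname{Re}(Qu,M_1u)+\mathcal R,\tag{2.7}$$
$$\mathcal R=2\operatorname{Re}\int\Big\{\big((2\delta+1)g-g'\big)\langle w,v\rangle-\tfrac14g\langle v_1,v\rangle\Big\}.$$
If $g=1$, the bounds $\|v_j\|\le(\delta+1)^{-j}\|v\|$ and (2.5) give $|\mathcal R|\le8\|v\|_\Psi^2$. This proves the first assertion.

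Now let $\delta\le8$ and $K\ge1$. Until $K$ is fixed, constants are independent of it. We have $-g'=K\langle z\rangle^{-2}g$. Put
$$\mathcal J=\int g\langle z\rangle^{-2}\big(E_0+\langle z\rangle^{-2}|v|^2\big).$$
We use $z^2+\langle z\rangle^{-2}\ge\frac34\langle z\rangle^2$, and we integrate the inequality $(|v_{j+1}|^2)'\le|v_j|^2-|v_{j+1}|^2$ against $g$. This gives
$$\int g|v|^2\lesssim\mathcal J,\qquad\int|g'|\langle z\rangle^2|v|^2\lesssim K\mathcal J,\qquad\int(g+|g'|)|v_j|^2\lesssim\mathcal J\quad(j\ge1).\tag{2.8}$$
Hence $|\mathcal R|\lesssim\sqrt K\mathcal J+\int gz^2|v_1|^2$.

To bound the last integral we pair the identity
$$-S^{3/2}Qu=(\partial^2+z^2+H)v_1-3zv_2+\tfrac{15}4v_3$$
with $gv_1$. We have $\operatorname{Re}\langle Hv_1,v_1\rangle\ge-\delta^2|v_1|^2$. By (2.8) and $\partial v_1=v-v_1$,
$$\int g\langle\partial^2v_1,v_1\rangle=\int(2\delta g-g')\langle\partial v_1,v_1\rangle-\int g|\partial v_1|^2=O(\sqrt K\mathcal J).$$
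Applying the Cauchy–Schwarz inequality and (2.8) to the terms in $v_2$ and $v_3$, we conclude that $\int gz^2|v_1|^2\lesssim|(Qu,M_2u)|+\sqrt K\mathcal J$.

On the left of (2.7),
$$\int(-g')E_0=K\mathcal J-\int g\,\big(\langle z\rangle^{-2}|v|^2\big)'\ge(K-C)\mathcal J,$$
because $(|v|^2)'\le2|v||\partial v|$. We now fix $K$ large. Then $g\approx1$, and
$$\mathcal J+\delta\|v\|_\Psi^2\lesssim|(Qu,M_1u)|+|(Qu,M_2u)|.$$
Finally,
$$\|u\|^2=((\partial+1)v,\omega S^*v)\le\|\langle z\rangle^{-1}(\partial+1)v\|\,\|\langle z\rangle\omega S^*v\|\lesssim\mathcal J^{1/2}\|v\|_\Psi,$$
so that $\delta\|u\|^2\lesssim\mathcal J+\delta\|v\|_\Psi^2$. $\square$

*Proof of Proposition 2.1.* Put $Z=[u]$ if $\delta\ge8$ and $Z=[u]+\|u\|$ otherwise. The two lemmas give $\delta Z^2\lesssim\sum_j|(Qu,M_ju)|$, where $M_2$ is absent if $\delta\ge8$.

We claim that $\|M_ju\|_{1/2}\lesssim\gamma^{1/2}Z$. For $M_0$ this is Lemma 2.2. If $\delta\ge8$, then $M_1=\partial/\omega$, and the claim follows from (2.5) and Lemma 2.2. If $\delta<8$, then $M_1,M_2$ are pseudodifferential operators of order 0 in $z$, uniformly in $\delta$. They are bounded, they have bounded commutators with $z$ and $\tau$, and they commute with the $\pi_j$. By (2.3) they are bounded for the norm $\|(W+\gamma)u\|$. Interpolation gives $\|M_ju\|_{1/2}^2\lesssim\|u\|_{1/2}^2+\gamma\|u\|^2\lesssim\gamma Z^2$.

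Therefore $\delta Z\lesssim\gamma^{1/2}\|Qu\|_{-1/2}$, and $\mu\|u\|_{1/2}\lesssim\delta\gamma^{-1/2}Z\lesssim\|Qu\|_{-1/2}$. $\square$

## 3. Composition and localization of PDO's

Write $X=(x,\xi)$ and $Z=(t,X)\in\mathbb R^d$, where $d=2n+1$. Let $b^w=b^w(t,x,hD_x)$ be the semiclassical Weyl quantization and $\#$ its composition law, with $t$ as a parameter. We use the following theorem of Fefferman and Phong [10]. A complete proof is in [12].

**Lemma 3.1.** *A nonnegative function $a\in C^{3,1}(\mathbb R^d)$ with bounded fourth derivatives is a sum of $k=k(d)$ squares of real $C^{1,1}$ functions $f_j$, with $\|\nabla^2f_j\|_\infty^2\le C_d\|\nabla^4a\|_\infty$.*

**Proposition 3.1.** *Let $a(Z)\ge0$ satisfy $|\partial_t^j\partial_X^\alpha a|\le C_\alpha$ for $j\le4$ and all $\alpha$. Let $0<h\le\hbar\le1$, and let $A\ge0$ be an operator on $L^2(\mathbb R^{1+n})$ with $\|A-a^w\|\le C'\hbar^{4/3}$. Put $W^2=\mu^2+\hbar^2D_t^2+A$. There are $C_0,C$, depending only on $n$, $C'$ and the $C_\alpha$, such that*
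$$\mu\|W^{1/2}u\|\le C\big\|W^{-1/2}\big((\hbar D_t-i\mu)^2-A\big)u\big\|,\qquad u\in\mathcal S,\quad\mu\ge C_0\hbar^{2/3}.$$

*Proof.* Let $r=\hbar^{1/3}$ and $d_Y(Z)=\langle(Z-Y)/r\rangle$ for $Y\in\mathbb R^d$. We write $b\in S(m)$ if $|\partial_X^\alpha b|\le C_\alpha h^{-|\alpha|/2}m$ for all $\alpha$, uniformly in all parameters. Our weights $m$ are constants times powers of $d_Y$. They are admissible because $r\ge h^{1/2}$. Thus $S(m)\#S(m')\subset S(mm')$, and symbols in $S(1)$ give bounded operators [11, §§18.5–18.6].

*Step 1: a sum of squares of operators.* We take $f_j$ from Lemma 3.1 and regularize at the scale $h^{1/2}$, in the spirit of [20], [12]. The $f_j$ are bounded, and hence so are their gradients. Let $G\in C_0^\infty(\mathbb R^d)$ be real, with integral 1 and vanishing moments of orders 1 and 2. Put $G_h=h^{-d/2}G(\cdot/h^{1/2})$ and $\phi_j=f_j*G_h$. Then $\partial_Z^\alpha\phi_j\in S(1)$ for $|\alpha|\le2$, and Taylor's formula gives $a*G_h-a\in S(h^{3/2})$. Furthermore
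$$(f_j^2*G_h-\phi_j^2)(Z)=\frac12\iint\big(f_j(Y)-f_j(Y')\big)^2G_h(Z-Y)G_h(Z-Y')\,dY\,dY'.$$
The right side vanishes identically when $f_j$ is replaced by an affine function. To estimate its derivatives at $Z_0$, subtract the same expression for the affine Taylor polynomial of $f_j$ at $Z_0$. The two squares differ by $O(h^{3/2})$ on the support of the integrand, and all derivatives fall on $G_h$. Hence $a-\sum\phi_j^2\in S(h^{3/2})$.

The remainder after the Poisson bracket in the Weyl product involves only second derivatives of the factors, so $\phi_j\#\phi_j-\phi_j^2\in S(h^2)$. With $\Phi_0=\hbar D_t$ and $\Phi_j=\phi_j^w$ we obtain
$$\Big\|A-\sum_{j\ge1}\Phi_j^2\Big\|\le C\hbar^{4/3}\le CC_0^{-2}\mu^2.$$
For large $C_0$ the norms defined by $A$ and by $\Phi$ are therefore equivalent for $|\sigma|\le1$. The difference of the two operators contributes at most $CC_0^{-2}\mu\|u\|_{1/2}$. So it suffices to prove (2.1) for $\Phi$.

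*Step 2: comparison with affine symbols.* Take a real $\chi\in C_0^\infty(\mathbb R^d)$ with $\int\chi^2=1$. Put $\chi_Y(Z)=r^{-d/2}\chi((Z-Y)/r)$ and $(Iu)(Y)=\chi_Y^wu$. Since
$$\int\chi_Y\#\chi_Y\,dY=\int\chi_0\#\chi_0\,dZ=\int\chi_0^2\,dZ=1,$$
$I$ is an isometry into $L^2(\mathbb R^d_Y\times\mathbb R^{1+n})$. Both $I$ and $I^*$ preserve $\mathcal S$.

Let $\ell_j(Z)=\phi_j(Y)+\nabla\phi_j(Y)\cdot(Z-Y)$, and put $L_0=\hbar D_t$, $L_j=\ell_j^w$. For each fixed $Y$ this family is affine. By Friedrichs' lemma $\mathcal S$ is dense in $\{U\in L^2:L_jU\in L^2\text{ for all }j\}$, so the operator $W$ of the family $L$ is the direct integral of those for fixed $Y$. Squaring the estimate of Proposition 2.1 and integrating in $Y$, we see that $L$ satisfies (2.1).

It remains to check the hypotheses of Lemma 2.1. Let $\Sigma=\bigcap_MS(r^{-d/2}d_Y^{-M})$. If $b_Y\in\Sigma$, then $\int\bar b_Y\#b_Y\,dY\in S(1)$, so $u\mapsto(b_Y^wu)_Y$ is bounded. The operators $B_j$ and $L_lB_j-B_j\Phi_l$ have the symbols $\Delta_j\chi_Y$ and $\Delta_l\Delta_j\chi_Y$, where
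$$\Delta_0b=\hbar D_tb,\qquad\Delta_jb=\ell_j\#b-b\#\phi_j=-ih\{\ell_j,b\}+b\#(\ell_j-\phi_j).$$
Now $h\le\hbar=r^3$, the constants $\nabla\ell_j$ are bounded, and
$$\nabla^q\chi_Y\in r^{-q}\Sigma,\qquad\ell_j-\phi_j\in S(r^2d_Y^2),\qquad\nabla(\ell_j-\phi_j)\in S(r\,d_Y).$$
Therefore $\Delta_j\chi_Y\in r^2\Sigma$. Leibniz' rule gives $\nabla\Delta_j\chi_Y\in r\Sigma$, and then $\Delta_l\Delta_j\chi_Y\in r^4\Sigma$. Since $r^2\le\mu/C_0$, Lemma 2.1 applies when $C_0$ is large. $\square$

## 4. Energy estimates

In proving Theorem 1.1 we may assume $N\le4$. Put
$$\kappa=1/s,\qquad\kappa_0=2/(N+2),\qquad\text{so that }\ 1/3\le\kappa_0\le\kappa<1.$$
In this section the hypotheses of Theorem 1.1 hold with $J=\mathbb R$. We also assume that the coefficients vanish for large $|t|$ and do not depend on $x$ for large $|x|$. Then there is $\rho_0>0$ such that the Fourier transform in $x$ of each coefficient $f$ is a measure satisfying
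$$\int e^{2\rho_0|\xi|^\kappa}|\hat f(t,d\xi)|\le C.\tag{4.1}$$

Write $P=D_t^2-A+B$ with $A=\sum D_ia_{ij}D_j$. For $\theta,\nu>0$ and a continuous function $\rho(t)$ with $|\rho|\le\rho_0$, put
$$\Gamma=\theta\langle D\rangle^\kappa+\nu,\qquad A^\sharp=e^{\rho(t)\langle D\rangle^\kappa}(A-B)e^{-\rho(t)\langle D\rangle^\kappa},\qquad P^\sharp=(D_t-i\Gamma)^2-A^\sharp,$$
where $D=D_x$. On an interval where $\rho'=-\theta$, $P^\sharp$ is the conjugate of $P$ by $e^{\rho(t)\langle D\rangle^\kappa-\nu t}$. By (4.1), $A^\sharp$ maps $H^{\sigma+2}$ to $H^\sigma$ for every $\sigma$.

**Theorem 4.1.** *There are $T_0,\theta_0,\nu_0>0$ such that, if*
$$\nu\ge\nu_0,\qquad|\rho(t)|\le\min\{\rho_0,T_0\theta\},\qquad\theta\lambda^\kappa+\nu\ge\theta_0\lambda^{\kappa_0}\ \text{ for all }\lambda\ge1,\tag{4.2}$$
*then*
$$\|\langle D\rangle^{-\sigma}u\|\le\|\langle D\rangle^{-\sigma}P^\sharp u\|,\qquad u\in\mathcal S(\mathbb R^{1+n}),\quad\sigma=0,2.$$
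*The same holds for the adjoint of $P^\sharp$. The constants depend only on $n,N,s$, the bounds for the coefficients, and the constants in (1.3) and (4.1).*

We decompose into thin frequency shells. Let $0<\eta\le1/3$. Take a real $\varphi\in C_0^\infty((-1,1))$ with $\sum_{l\in\mathbb Z}\varphi(\cdot-l)^2=1$, and a real $\psi\in C_0^\infty(\mathbb R^n)$ equal to 1 for $|\xi|\le3$. For $l\ge0$ set
$$\lambda_l=e^{l\eta},\qquad m_l=\theta\lambda_l^\kappa+\nu,\qquad\varphi_l=\varphi(\eta^{-1}\log\langle D\rangle-l),\qquad\psi_l=\psi(D/\lambda_l),$$
$$A_l=\psi_lA\psi_l,\qquad Q_l=(D_t-im_l)^2-A_l,\qquad W_l^2=m_l^2+D_t^2+A_l.$$

**Lemma 4.1.** *If $m_l\ge\theta_0\lambda_l^{\kappa_0}$ with $\theta_0$ large, then $m_l\|W_l^{1/2}u\|\le C\|W_l^{-1/2}Q_lu\|$. The constants are independent of $l,\eta,\theta,\nu$.*

*Proof.* Let $h=1/\lambda_l$ and $\varepsilon=h^{\kappa_0}$. The Weyl calculus gives $\|h^2A_l-(\psi^2a)^w\|\le Ch^2$. Let $a^\flat$ be the mollification of $\psi^2a$ in $t$ at scale $\varepsilon$, by a real kernel whose moments of orders 1, 2, 3 vanish. Then
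$$|\partial_X^\alpha(a^\flat-\psi^2a)|\le C_\alpha\varepsilon^N,\qquad|\partial_t^j\partial_X^\alpha a^\flat|\le C_\alpha\max\{1,\varepsilon^{N-j}\}\quad(j\le4).$$
Put $t=\vartheta t'$ with $\vartheta=\varepsilon^{1-N/4}$. Since $\vartheta^j\varepsilon^{N-j}\le1$ for $j\le4$, the nonnegative symbol $a^\flat(\vartheta t',X)+C\varepsilon^N$ satisfies the bounds of Proposition 3.1 uniformly. We have $hD_t=\hbar D_{t'}$ with $\hbar=h/\vartheta$, and
$$\hbar^{4/3}=\varepsilon^N,\qquad\hbar^{2/3}=h\lambda_l^{\kappa_0}.$$
Apply Proposition 3.1 to $h^2A_l$ with $\mu=hm_l$. $\square$

The next lemma concerns a fixed time. Its proof is in the Appendix.

**Lemma 4.2.** *Let $R_{lk}=\varphi_lA^\sharp\varphi_k-A_l\varphi_l\varphi_k$ and $\omega_l=|\rho|\lambda_l^\kappa+\lambda_l^{1/3}$. If $|l-k|>2$, then $\|R_{lk}\|\le C_\eta(\lambda_l\lambda_k)^{-3}$. If $|l-k|\le2$ and $j\in\{l,k\}$, then*
$$\|R_{lk}w\|+\|R_{lk}^*w\|\le C_\eta\,\omega_l\big((A_jw,w)^{1/2}+\omega_l\|w\|\big).$$

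*Proof of Theorem 4.1.* Let $u_l=\varphi_lu$, so that $u=\sum\varphi_ku_k$. Then
$$Q_lu_l=\varphi_lP^\sharp u+\sum_k(R'_{lk}+R_{lk})u_k,\qquad R'_{lk}=i(\Gamma-m_l)(2D_t-i\Gamma-im_l)\varphi_l\varphi_k.$$
On the support of $\varphi_l$ we have $|\Gamma-m_l|\le C\eta m_l$. By (4.2), $\omega_l\le\varepsilon m_l$ with $\varepsilon=T_0+1/\theta_0$, which we take at most 1.

Let $|l-k|\le2$, $R=R'_{lk}+R_{lk}$ and $\varepsilon'=C\eta+C_\eta\varepsilon$. By Lemma 4.2,
$$\|Rw\|\le\varepsilon'm_k\|W_kw\|,\qquad\|R^*w\|\le\varepsilon'm_k\|W_lw\|.$$
Interpolation gives $\|W_l^{-1/2}Rw\|\le\varepsilon'm_k\|W_k^{1/2}w\|$. For $|l-k|>2$ we have $R'_{lk}=0$.

Put $c_l=\lambda_l^{-\sigma}m_l\|W_l^{1/2}u_l\|$. Since $W_l\ge m_l\ge\nu$, Lemmas 4.1 and 4.2 yield
$$c_l\le C\nu^{-1/2}\lambda_l^{-\sigma}\|\varphi_lP^\sharp u\|+C\varepsilon'\sum_{|k-l|\le2}c_k+C_\eta\nu^{-2}\sum_k(\lambda_l\lambda_k)^{-1}c_k.$$
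We choose first $\eta$ small, then $T_0$ and $1/\theta_0$ small, and then $\nu_0$ large. The two sums are then absorbed in $\ell^2$. As $c_l\ge\nu^{3/2}\lambda_l^{-\sigma}\|u_l\|$, the estimate follows.

After the change $t\mapsto-t$, the adjoint of $P^\sharp$ has the same form, with $-\rho$ and $B^*$ in place of $\rho$ and $B$. $\square$

## 5. Proof of Theorem 1.1

We first establish a quantitative statement under the assumptions of Section 4. Let $\hat c^2=\sup_{t,x,|\xi|=1}a(t,x,\xi)$.

**Proposition 5.1.** *Let $0<\varrho\le\rho_0$ and $\theta\ge\varrho/T_0$. If $\kappa=\kappa_0$, assume also $\theta\ge\theta_0$. If $e^{\varrho\langle D\rangle^\kappa}u_j\in H^2$ for $j=0,1$, then the Cauchy problem has a unique solution $u\in C^1([0,\varrho/\theta);L^2)$. It satisfies*
$$\sum_{j=0}^1\|e^{(\varrho-\theta t)\langle D\rangle^\kappa}D_t^ju(t)\|_{H^{-3}}\le C\sum_{j=0}^1\|e^{\varrho\langle D\rangle^\kappa}u_j\|_{H^2},\tag{5.1}$$
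*and $\operatorname{supp}u(t)$ lies within distance $\hat ct$ of the support of the data.*

*Proof.* We begin with a causality property, valid under (4.2):

(∗) *If $w\in L^2(\mathbb R^{1+n})$, and $P^\sharp w\in L^2(\mathbb R;H^{-2})$ vanishes for $t<t_1$, then $w=0$ for $t<t_1$.*

The equation shows that $w\in L^2\cap H^2(\mathbb R;H^{-2})$. By density, Theorem 4.1 with $\sigma=2$ holds on this space. For large negative $t$ we have $(D_t-i\Gamma)^2w=0$, and hence $w=0$ there because $w\in L^2$. We may therefore apply the estimate to $e^{-\nu'(t-t_1)}w$, with $\nu+\nu'$ in place of $\nu$. The right side stays bounded as $\nu'\to\infty$, which proves (∗).

*Uniqueness.* Let $u$ be a solution with zero data, extended by 0 to $t<0$. We apply (∗) with $\theta_0$ in place of $\theta$, and with $\rho(t)=-\theta_0t$ on $[0,t_2]$, constant on either side. Here $t_2\le\min\{T_0,\rho_0/\theta_0\}$ lies in the interval of existence. Take $w=e^{-t\Gamma}\chi(t)u$, where $\chi=1$ for $t\le t_1<t_2$ and $\chi=0$ for $t\ge t_2$. Then $u=0$ for $t<t_1$. Repeating the argument gives $u=0$.

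*Existence.* Let $\rho(t)=\varrho-\theta t$ on $[0,\varrho/\theta]$, constant on either side. Then (4.2) holds for large $\nu$. Let
$$F=-e^{\rho(t)\langle D\rangle^\kappa-\nu t}P(u_0+itu_1)$$
on this interval, and $F=0$ elsewhere. Its $L^2$ norm is bounded by the right side of (5.1). The adjoint estimate with $\sigma=0$ and the Hahn–Banach theorem give $w\in L^2$ with $P^\sharp w=F$ and $\|w\|\le\|F\|$. The equation bounds $w$ in $H^2(\mathbb R;H^{-2})\subset C^1(\mathbb R;H^{-2})$, and (∗) gives $w=0$ for $t<0$. Hence
$$u=u_0+itu_1+e^{\nu t-\rho(t)\langle D\rangle^\kappa}w$$
solves the problem and satisfies (5.1).

*Support.* As in [7], we approximate by strictly hyperbolic operators. Mollify the coefficients in $t$ at scale $\varepsilon$ with a nonnegative kernel, and add $\varepsilon\chi(t)\delta_{ij}$ to $a_{ij}$, where $0\le\chi\le1$ is a cutoff equal to 1 on $[0,T_0]$. Condition (1.3) is preserved by Jensen's inequality, and all bounds are uniform in $\varepsilon$. So the corresponding solutions satisfy (5.1) uniformly. By the classical local energy inequality they propagate with speed at most $(\hat c^2+\varepsilon)^{1/2}$. By (5.1), the equation and Ascoli's theorem, a subsequence converges locally to a solution for $P$ satisfying (5.1). This solution is $u$, by uniqueness. $\square$

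*Proof of Theorem 1.1.* Let the data be supported in $|x|\le R$. Multiply $a_{ij},b_j,c$ by a Gevrey cutoff $0\le\chi(t,x)\le1$ which has compact support in $J\times\mathbb R^n$ and equals 1 near $[0,T]\times\{|x|\le R+\hat cT\}$. This preserves (1.3). Proposition 5.1 applies for small $\varrho$, and by the support property its solution solves the original equation. By (5.1) and the equation, it is $C^2$ in $t$ with values in $\mathcal G_0^s$.

If $s<s^*$, take $\theta=\varrho/T_0$. The time of existence is then $T_0$, whatever $\varrho$ is. We restart at $T_0/2$ with a smaller $\varrho$, and reach $T$ in finitely many steps. Uniqueness follows from Proposition 5.1, with a cutoff equal to 1 near the support of the solution considered. $\square$

*Proof of Corollary 1.1.* Write $x_0=t$ and $p=\sum g^{\alpha\beta}\xi_\alpha\xi_\beta$. The Weyl quantization of $p$ has the form
$$\sum D_\alpha g^{\alpha\beta}D_\beta+\sum q_\alpha g^{\alpha\beta}D_\beta+c,$$
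with $q_\alpha=0$. This form, with arbitrary Gevrey functions $q_\alpha$ and $c$, is preserved by Gevrey changes of coordinates, by multiplication by nonvanishing real Gevrey functions, and by conjugation by $e^f$ with $f$ Gevrey.

Divide by $g^{00}$. Straighten the vector field $\sum g^{0\beta}\partial_\beta$, keeping $t$, so that $g^{0j}=0$ for $j\ge1$. Then remove $q_0$ by choosing $f$ with $2D_tf=-q_0$. We arrive at (1.1) with $b_j=-\sum_iq_ia_{ij}$. Thus $|b\cdot\xi|^2\le Ca$, which implies (1.3).

After cutting off the coefficients and the data, Theorem 1.1 gives existence. For $s<3$ the solution exists in a fixed truncated cone, for every initial time near 0. Uniqueness of $C^2$ solutions in that cone follows by Holmgren's duality argument, using Theorem 1.1 for $P^*$ with time reversed. The last assertion follows from Theorem 1.2, since $P_0$ is the Weyl quantization of its principal symbol. $\square$

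## 6. Proof of Theorem 1.2

We follow the usual scheme of contradicting an a priori estimate by exact solutions (see [14], [15]). The solutions come from the next lemma, proved in the Appendix.

**Lemma 6.1.** *There are $\tau_0$ with $\operatorname{Im}\tau_0>0$ and an entire function $w\not\equiv0$ such that $w''+(y^2+\tau_0)^2w=0$ and $w,w'$ are bounded on $\mathbb R$.*

Let $\mathcal B$ be the Banach space of pairs $(u_0,u_1)$ of smooth functions on $\{|x|\le1\}$ with finite norm $\sup_{j,\alpha,x}|\partial^\alpha u_j|/|\alpha|!^s$. Let $K_m=\{0\le t\le m^{-2}-|x|^2\}$. For large $m$, Holmgren's theorem shows that a solution of $P_0u=0$ in $C^2(K_m)$ is determined by its data.

Suppose that the theorem is false. Using a cutoff, we see that every element of $\mathcal B$ has a solution in some $C^2(K_m)$. For each $m$, the triples $(u_0,u_1,u)\in\mathcal B\times C^2(K_m)$ solving the problem form a Banach space. By Baire's theorem, its projection to $\mathcal B$ has nonmeager range for some large $m$. By the open mapping theorem and uniqueness, this projection is an isomorphism. Hence all solutions with data in $\mathcal B$ satisfy
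$$\sup_{K_m}|u|\le C\|(u_0,u_1)\|_{\mathcal B}.\tag{6.1}$$

A direct computation shows that
$$U_\lambda=\exp\big(i\lambda^3(x_2-tx_1^2)-i\lambda\tau_0t\big)\,w(\lambda x_1),\qquad\lambda\ge1,$$
solves $P_0U_\lambda=0$. Let $V(x_1)=w(\lambda x_1)$. The vector $(V,\lambda^{-3}V')$ is uniformly bounded on $\mathbb R$. It solves a first order system whose coefficients are $O(\lambda^3)$ for complex $|x_1|\le2$. By Gronwall's inequality, the data of $U_\lambda$ are bounded by $C\lambda^3e^{C\lambda^3\varepsilon}$ on polydiscs of radius $\varepsilon\le1$ centered in the real unit ball.

Take $\varepsilon=\lambda^{3/s-3}$. Then $\varepsilon^{-k}\le k!^{s-1}e^{(s-1)\lambda^{3/s}}$, so Cauchy's inequalities bound the norm of the data in $\mathcal B$ by $C\lambda^3e^{C\lambda^{3/s}}$.

On the other hand, choose $y_0\in\mathbb R$ with $w(y_0)\ne0$, and $0<t_0<m^{-2}$. For large $\lambda$ the point $(t_0,y_0/\lambda,0)$ lies in $K_m$, and there $|U_\lambda|=|w(y_0)|e^{\lambda t_0\operatorname{Im}\tau_0}$. Since $s>3$, this contradicts (6.1) as $\lambda\to\infty$. $\square$

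## 7. Appendix

### 7.1. Proof of Lemma 4.2

Constants may depend on $\eta$. Write $\lambda=\lambda_l$ and $\omega=\omega_l$, and identify Fourier multipliers with their symbols. Put
$$G_0(\xi,\zeta)=\varphi_l(\xi)e^{\rho(\langle\xi\rangle^\kappa-\langle\zeta\rangle^\kappa)}\varphi_k(\zeta),\qquad G=G_0-\psi_l(\xi)\varphi_l(\zeta)\varphi_k(\zeta).$$
On the Fourier side, the kernel of $R_{lk}$ is $(2\pi)^{-n}$ times
$$G\sum\xi_i\zeta_j\hat a_{ij}(\xi-\zeta)-G_0\Big(\sum\zeta_j\hat b_j(\xi-\zeta)+\hat c(\xi-\zeta)\Big).$$
Recall that $|\langle\xi\rangle^\kappa-\langle\zeta\rangle^\kappa|\le|\xi-\zeta|^\kappa$. If $|l-k|>2$, then $G=G_0$, and $|\xi-\zeta|\ge C^{-1}\max\{\lambda_l,\lambda_k\}$ on its support. The first assertion follows from (4.1) and Young's inequality.

Let $|l-k|\le2$. Then $G$ and $G_0$ are supported in $|\xi|+|\zeta|\le C\lambda$. Their derivatives of order $m\le2$ are bounded by $C(\omega/\lambda)^me^{\rho_0|\xi-\zeta|^\kappa}$, and $G(\zeta,\zeta)=0$. Expand $G\xi_i$ to first order and $G_0$ to order zero at $\xi=\zeta$. By (4.1) and Young's inequality, $\|R_{lk}-q(x,D)\|\le C\omega^2$, where
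$$q(x,\zeta)=\varphi_k\big(\nabla\varphi_l+\rho\,\varphi_l\nabla\langle\zeta\rangle^\kappa\big)\cdot D_xa(t,x,\zeta)-\varphi_l\varphi_k\,b\cdot\zeta.$$
The symbol $q/\omega$ is bounded in $S(\lambda,g_\lambda)$, where $g_\lambda=dx^2+\lambda^{-2}d\zeta^2$. So we may replace $q(x,D)$ by the Weyl quantization $q^w(x,D)$, with an error $O(\omega)$.

On the support of $q$ we have $\psi_j=1$. Glaeser's inequality $|\nabla_xa|^2\le Ca|\zeta|^2$, condition (1.3) and the bound $\lambda\le\omega^3$ give there
$$|q|^2\le C(\omega^2a+\lambda a^{1/2})\le C\omega^2(\psi_j^2a+\omega^2).$$
The Fefferman–Phong inequality states that a nonnegative symbol in $S(\lambda^2,g_\lambda)$ has Weyl quantization bounded below by a constant ([10], [11, Theorem 18.6.8]). We apply it to $C(\psi_j^2a+\omega^2)-q_1^2$, where $q_1=\operatorname{Re}q/\omega$ or $\operatorname{Im}q/\omega$. Since $(q_1^w)^2-(q_1^2)^w$ and $A_j-(\psi_j^2a)^w$ are uniformly bounded, and $\omega\ge1$, we get
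$$\|q_1^ww\|^2\le C\big((A_jw,w)+\omega^2\|w\|^2\big).$$
This proves the estimate for both $R_{lk}$ and $R_{lk}^*$. $\square$

### 7.2. Proof of Lemma 6.1

Pham The Lai and Robert [18], in connection with analytic hypoellipticity, proved that there are $\zeta\in\mathbb C$ and $0\ne f\in\mathcal S(\mathbb R)$ with
$$f''=(y^2+\zeta)^2f.$$
We rotate this solution in the complex plane. By conjugation we may assume $\operatorname{Im}\zeta\ge0$. Taking its even or odd part, we may assume that $f$ is even or odd. The function $f$ is entire and decays at $+\infty$. By [19, Theorem 6.1], after normalization,
$$f(y)\sim y^{-1}e^{-y^3/3-\zeta y},\qquad f'(y)\sim-y\,e^{-y^3/3-\zeta y}$$
as $y\to\infty$ in closed subsectors of $|\arg y|<\pi/2$.

For $0\le\vartheta\le\pi/6$ the function $f_\vartheta(y)=f(e^{-i\vartheta}y)$ satisfies
$$f_\vartheta''=e^{-6i\vartheta}(y^2+e^{2i\vartheta}\zeta)^2f_\vartheta.$$
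If $\vartheta<\pi/6$, it decays rapidly on $\mathbb R$, and hence
$$\|f_\vartheta'\|^2+e^{-6i\vartheta}\int(y^2+e^{2i\vartheta}\zeta)^2|f_\vartheta|^2\,dy=0.$$
As $0\le6\vartheta<\pi$, this shows that $e^{2i\vartheta}\zeta$ is not real. By continuity in $\vartheta$, the number $\tau_0=e^{i\pi/3}\zeta$ satisfies $\operatorname{Im}\tau_0\ge0$.

Put $w=f_{\pi/6}$. Then $w''+(y^2+\tau_0)^2w=0$, and as $y\to+\infty$
$$|w|\sim y^{-1}e^{-y\operatorname{Im}\tau_0},\qquad w'/w\sim iy^2.$$
If $\tau_0$ were real, $\operatorname{Im}(w'\bar w)$ would be constant. But it vanishes at 0 by parity, and it would tend to 1 at $+\infty$. Hence $\operatorname{Im}\tau_0>0$. The asymptotics and parity show that $w$ and $w'$ are bounded on $\mathbb R$. $\square$
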